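\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\def\e{{\rm e}}
\def\im{{\rm i}}
\def\id{\,{\rm d}}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\ee{\mathbf e}
\def\one{\mathbf 1}
\def\bigO{\mathcal O}
\def\Tr{\operatorname{Tr}}
\def\erfc{\operatorname{erfc}}
\def\lgp{\operatorname{lg}}
\def\reg{\operatorname{reg}}
\def\dv{\operatorname{div}}
\def\Area{\operatorname{Area}}

\title[Multiple geometric diffraction and the wave trace]{Multiple geometric diffraction and the wave trace of flat surfaces and polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The wave trace of a flat surface with cone points, or of a polygon, can be singular only at the lengths of closed geodesics, which are allowed to turn at the cone points. The singularity is well understood when no turn lies on a shadow boundary. On a shadow boundary the diffraction coefficient is infinite, and the rigorous theory of isolated geodesics has so far reached two such ``geometric'' diffractions. In this paper we remove that restriction. Borrowing from the smoothing of the higher-order Stokes phenomenon \cite{HKNO}, we treat successive diffractions as a chain of Cauchy kernels whose poles meet a saddle point simultaneously. We prove an exact trace formula with an explicit term for every closed geodesic, and show that each term has a convergent expansion at its length. For any number of geometric diffractions, the leading coefficient is a functional of a Brownian bridge. Applications include a proof of the formula of Bogomolny, Pavloff and Schmit for repeated orbits along the edge of a cylinder, and the fact that the spectrum of the surface determines the lengths of all closed geodesics that undergo no strict diffraction.
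\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The wave trace $w(t)=\sum_j\cos(t\sqrt{\lambda_j})$ links the eigenvalues of a Laplacian to closed geodesics. On a smooth compact manifold its singularities in $t>0$ occur at lengths of closed geodesics, and their leading coefficients are geometric invariants \cite{Chaz,DG}.

On a polygon, or on a flat surface with cone points, waves also diffract. Sommerfeld \cite{Som} solved the problem of one vertex in 1896, and Cheeger and Taylor \cite{CT} treated general cones. Wunsch \cite{Wun} and Hillairet \cite{Hil} showed that the singularities of $w$ remain confined to lengths of closed geodesics, provided that these may leave a cone point in any direction. Hillairet found the leading singularity due to a cylinder of periodic orbits, and that due to a geodesic all of whose diffractions are \emph{strict}, meaning that they avoid the shadow boundaries. Ford and Wunsch \cite{FW} extended the latter result to conic manifolds.

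On a shadow boundary the diffraction is called \emph{geometric}, and the diffraction coefficient has a pole. This case cannot be dismissed as exceptional. Every diffraction on the edge of a cylinder is geometric, and repeating the orbit produces arbitrarily many of them. In 2000 Bogomolny, Pavloff and Schmit \cite{BPS} used the Kirchhoff approximation to predict the contributions of several such orbits. In 2018 Ford, Hassell and Hillairet \cite{FHH} rigorously treated an isolated geodesic with two geometric diffractions, by means of distributions associated with intersecting Lagrangian manifolds. To our knowledge, the singularity due to a general closed geodesic has remained undetermined.

In this paper we determine it. We do so by proving an exact formula for $w(t)$, valid for all $t>0$, on every compact oriented flat surface with cone points and on every polygon with Dirichlet or Neumann conditions. No assumption is made on the angles or on collinearity of the vertices.

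The method comes from exponential asymptotics. Berry \cite{Berry} showed that a Stokes jump is smoothed by an error function. Howls, King, Nemes and Olde Daalhuis \cite{HKNO} showed that two simultaneous jumps are smoothed by a Gaussian convolution of an error function. Their idea is to encode the jumps exactly as poles in a chain of Cauchy kernels, and then to approximate the exponent by a quadratic while leaving all the poles in place. A shadow boundary is a jump of the same kind, and we apply this idea to closed chains of arbitrary length.

Two other ingredients have earlier sources. The multiple scattering series for the Green function was found by \v S\v tov\'\i\v cek \cite{Sto} for magnetic solenoids, and by Hannay and Thain \cite{HT} for polygons; we prove the version we need, with collinear vertices allowed. Gaussian path integrals for collinear edges appear in the engineering literature \cite{Lee,MHI}. The main new step is the exact integration of the diagonal of the Green function. We write it as the divergence of a vector field that jumps only across closed geodesics.

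The paper has three parts. The first (\S\ref{background}--\ref{summary}) gives the background and the results, which are summarised in \eqref{trace}, \eqref{strict} and \eqref{geometric}. The second (\S\ref{appone}--\ref{appthree}) contains three applications. The third (\S\ref{proofs}--\ref{discussion}) contains the theorems, their proofs and a discussion. Polygons are treated in Appendix \ref{polygons}.

\section{Flat surface background}\label{background}

Let $X$ be a compact, connected, oriented surface with a flat metric that has a finite set $Q$ of cone points, of angles $\alpha_q>0$. Let $\Delta\ge0$ be the Friedrichs Laplacian and $w(t)=\Tr\cos(t\sqrt\Delta)$.

Near a cone point of angle $2\pi/m$, $m\in\mathbb N$, the surface is the quotient of a disc by a group of rotations. We continue straight lines through such a point by lifting them to the disc. Let $P\subset Q$ be the set of the remaining cone points.

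A \emph{segment} is a straight line of finite positive length whose interior avoids $P$. A \emph{path} is a finite concatenation of segments whose junctions, called \emph{vertices}, lie in $P$. At a vertex of cone angle $\alpha$, let $\theta\in\R/\alpha\mathbb Z$ be the anticlockwise angle from the reversed incoming segment to the outgoing one. For $\eps=\pm$, the vertex is \emph{$\eps$-geometric} if $\theta\equiv\eps\pi$. The path is then locally a limit of straight lines passing the vertex on side $\eps$, where $+$ means right and $-$ means left. Since $2\pi\notin\alpha\mathbb Z$, a vertex cannot have both signs. A vertex that is not geometric is \emph{strict}.

A \emph{closed diffractive geodesic} $\gamma$ is an oriented cyclic path with vertices $p_1,\dots,p_n$, $n\ge1$. We write $\ell_j$ for the length of the segment arriving at $p_j$, $L=L_\gamma=\sum\ell_j$ for the total length, and $N_\gamma$ for the ratio of $L$ to the least period of $\gamma$. A \emph{regular} closed geodesic is a periodic straight line. Regular closed geodesics sweep out cylinders, whose total area we record as
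\[
A(L)=\int_X\#\{\text{unit vectors at $x$ tangent to a straight line of period $L$}\}\id x .
\]
The period $L$ need not be the least one.

We need some elementary finiteness properties. Triangulate $X$ by Euclidean triangles, with $Q$ among their corners. A straight line subtends an angle of at most $\pi$ at any corner that it passes. Hence a path of length at most $R$ is specified by its endpoints and by a word of length $\bigO(R+1)$ listing the triangles and corners that it meets. This gives the following.
\begin{itemize}
\item[(F1)] At most $C\e^{CR}$ paths of length at most $R$ join two given points. Only finitely many closed diffractive geodesics have $L_\gamma\le R$, and only finitely many $L\le R$ have $A(L)>0$.
\item[(F2)] For each word, prescribing the angle at the first or last vertex, or at the base point of a loop, imposes an algebraic condition on the endpoints. The holonomy of loops of length at most $R$, pushed off each vertex through a bounded angle, takes only finitely many rotation angles.
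\end{itemize}

\section{The role of Cauchy kernels in encoding single and multiple diffraction}\label{kernels}

An operator on $L^2(\R)$ has \emph{symbol} $m(\nu)$ if its kernel is $\frac1{2\pi}\int m(\nu)\e^{-\im\nu(u-u')}\id\nu$. The basic example, for real $\omega\neq0$, is the Cauchy kernel
\begin{equation}\label{cauchy}
\frac1{2\pi}\,\frac1{\omega+\im(u-u')},\qquad\text{with symbol}\qquad
c_\omega(\nu)=\operatorname{sgn}(\omega)\,\e^{-\omega\nu}\one_{\omega\nu>0}.
\end{equation}
Diffraction by a cone of angle $\alpha$ is governed by Sommerfeld's function
\[
s_\alpha(z)=\frac1{2\alpha}\left(\cot\frac{\pi(z-\pi)}\alpha-\cot\frac{\pi(z+\pi)}\alpha\right).
\]
At a strict vertex, let $S(\theta)$ be the operator with kernel $s_\alpha(\theta+\im(u-u'))$. Summing \eqref{cauchy} over the poles of $s_\alpha$ gives its symbol
\begin{equation}\label{symbol}
m_\theta(\nu)=\frac{\e^{-a\nu}-\e^{-a'\nu}}{1-\e^{-\alpha\nu}},\qquad
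\begin{aligned}a&\equiv\theta-\pi,&0&\le a<\alpha,\\ a'&\equiv\theta+\pi,&0&<a'\le\alpha,\end{aligned}
\end{equation}
where the congruences are modulo $\alpha$. We use \eqref{symbol} to define $S(\theta)$ at geometric vertices as well. Note that $|m_\theta|\le1$ and $m_\theta(-\nu)=m_{-\theta}(\nu)$. As $\nu\to\eps\infty$, the symbol tends exponentially fast to $1$ if the vertex is $\eps$-geometric, and to $0$ otherwise. At a strict vertex its integral is the diffraction coefficient
\begin{equation}\label{coefficient}
D=2\pi s_\alpha(\theta)=\frac{\pi\sin(2\pi^2/\alpha)}{\alpha\sin\frac{\pi(\theta-\pi)}\alpha\sin\frac{\pi(\theta+\pi)}\alpha}\ne0 .
\end{equation}

When $\theta$ crosses a shadow boundary, a pole crosses the contour. From \eqref{symbol} we obtain the pointwise connection formula
\begin{equation}\label{connect}
\lim_{\delta\to0^+}m_{\eps(\pi+\delta)}=m_{\eps\pi},\qquad
\lim_{\delta\to0^+}m_{\eps(\pi-\delta)}=m_{\eps\pi}-1 .
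\end{equation}
In the second case we call the vertex \emph{lit}: a straight shortcut then passes it on side $\eps$.

Let $\kappa>0$. We write $E_r$ for the function $\e^{-\kappa r\cosh u}$, and also for multiplication by it. To a path $c$ from $x$ to $y$, with segment lengths $r_0,\dots,r_n$, total length $\ell_c$ and angles $\theta_1,\dots,\theta_n$, we attach
\begin{equation}\label{chain}
M_c=E_{r_n}S(\theta_n)E_{r_{n-1}}\cdots S(\theta_1)E_{r_0},\qquad
G_c(x,y)=\frac1{4\pi}\iint M_c(u_n,u_0)\id u_0\id u_n .
\end{equation}
Here $M_c(u_n,u_0)$ is the kernel of $M_c$. For $n=0$ this gives the free Green function $K_0(\kappa r_0)/2\pi$. The Green function of $\Delta+\kappa^2$ is the sum of all the $G_c$ (Theorem \ref{green}).

The chain \eqref{chain} should be compared with the second hyperterminant
\[
\iint\frac{\e^{\sigma_0\tau_0+\sigma_1\tau_1}\tau_0^{N_0}\tau_1^{N_1}}{(z-\tau_0)(\tau_0-\tau_1)}\id\tau_1\id\tau_0
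\]
studied in \cite{HKNO}. In both integrals, a pole crossing the contour produces a chain that is shorter by one link. At a geometric vertex the pole passes through the saddle point $u_0=\dots=u_n=0$. Successive geometric diffractions are therefore the counterpart of simultaneous Stokes phenomena.

\section{Summary of main results}\label{summary}

\subsection{The exact trace formula}
On the Fourier side, $E_r$ is convolution with the even Schwartz function
\[
g_r(\nu)=\frac1{2\pi}\int_\R\e^{-\kappa r\cosh u+\im\nu u}\id u .
\]
Let $\gamma$ be a closed diffractive geodesic, with symbols $m_1,\dots,m_n$ at its vertices. Put $b_\eps=1$ if all its vertices are $\eps$-geometric, and $b_\eps=0$ otherwise. With $\nu_0=\nu_n$, define
\begin{equation}\label{Igamma}
I_\gamma(\kappa)=\int_{\R^n}\Big(\prod_{j=1}^nm_j(\nu_j)-b_+\one_{\nu_1>0}-b_-\one_{\nu_1<0}\Big)\prod_{j=1}^ng_{\ell_j}(\nu_j-\nu_{j-1})\id\nu .
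\end{equation}
The integral converges absolutely. The subtraction is present only when $\gamma$ is the edge of a cylinder. The function $I_\gamma$ is the Laplace transform of a tempered distribution $J_\gamma$ supported in $[L_\gamma,\infty)$, which we construct in \S\ref{singproof}.

Theorem \ref{tracethm} states that, for $t>0$,
\begin{equation}\label{trace}
w(t)=-\frac{\Area(X)}{2\pi t^2}+c_X+\sum_{L}\frac{A(L)}{2\pi}\frac{{\rm d}}{{\rm d}t}\big(t^2-L^2\big)_+^{-1/2}+\sum_\gamma\frac{t\,J_\gamma(t)}{2N_\gamma}.
\end{equation}
The last sum runs over all closed diffractive geodesics, and $c_X=\frac1{12}\sum_q\big(\frac{2\pi}{\alpha_q}-\frac{\alpha_q}{2\pi}\big)$. Both sums are finite on bounded intervals of $t$.

In the next two subsections $\tau=t-L_\gamma$, and $f$ denotes a function that is real analytic on $[0,\infty)$, the endpoint included. The formulae are exact, and are proved in Theorem \ref{singthm}.

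\subsection{The singularity when at least one diffraction is strict}
Suppose that $\gamma$ has $k\ge1$ strict vertices, with coefficients $D_1,\dots,D_k$. They cut $\gamma$ into arcs of lengths $L_1,\dots,L_k$. Let the geometric vertices on the $i$th arc have signs $\eps_j$ and lie at distances $t_j$ from its beginning. For a standard Brownian bridge $\beta$ of duration $L_i$, put
\[
\mathsf P_i=\mathbb P\big(\eps_j\beta(t_j)>0\text{ for all }j\big)>0,
\]
so that $\mathsf P_i=1$ if there are no such vertices. Then
\begin{equation}\label{strict}
J_\gamma(t)=\tau_+^{k/2-1}f(\sqrt\tau),\qquad
f(0)=\frac1{\Gamma(k/2)}\prod_{i=1}^k\frac{D_i\,\mathsf P_i}{\sqrt{2\pi L_i}}\neq0 .
\end{equation}
Thus geometric diffractions do not change the order of the singularity. They multiply its strength by a probability.

\subsection{The singularity when every diffraction is geometric}
Let $p_j$ have sign $\eps_j$ and lie at distance $t_j$ along $\gamma$ from $p_1$. Let $\beta$ be a Brownian bridge of duration $L$. Then
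\begin{equation}\label{geometric}
J_\gamma(t)=\frac{W_\gamma}{\sqrt{2\pi L}}\,\delta(\tau)+\tau_+^{-1/2}f(\sqrt\tau),
\end{equation}
where
\begin{equation}\label{width}
W_\gamma=\begin{cases}
\mathbb E\Big(\min\limits_{\eps_j=+}\beta(t_j)-\max\limits_{\eps_j=-}\beta(t_j)\Big)_+>0&\text{if both signs occur},\\[2mm]
\mathbb E\min\limits_j\beta(t_j)\le0&\text{if all signs agree}.
\end{cases}
\end{equation}
The coefficient of $\delta(t-L)$ that $\gamma$ contributes to $w$ is therefore
\begin{equation}\label{mass}
\frac{W_\gamma}{2N_\gamma}\sqrt{\frac L{2\pi}}\,.
\end{equation}

\subsection{List of applications of the main results}
In \S\ref{appone} we evaluate the coefficients for short chains, where the function of \cite{HKNO} reappears. In \S\ref{apptwo} we treat repeated orbits along the edge of a cylinder. In \S\ref{appthree} we use the signs in \eqref{width} to rule out cancellation.

\section{Application: Two and three collinear vertices}\label{appone}

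Let an arc in \eqref{strict} contain two geometric vertices, which divide it into lengths $\ell_1,\ell_2,\ell_3$. The two values of the bridge have squared correlation $\ell_1\ell_3/((\ell_1+\ell_2)(\ell_2+\ell_3))$. Conditioning on the first value expresses $\mathsf P$ through the smoothing function of \cite{HKNO},
\[
\erfc(x;y;\lambda)=\frac2{\sqrt\pi}\int_x^\infty\e^{-(v-y)^2}\erfc(\lambda v)\id v .
\]
The result is
\[
\mathsf P=\tfrac14\erfc(0;0;-\eps_1\eps_2\lambda)=\frac14+\frac{\eps_1\eps_2}{2\pi}\arctan\lambda,\qquad
\lambda=\sqrt{\frac{\ell_1\ell_3}{\ell_2(\ell_1+\ell_2+\ell_3)}} .
\]
So the arctangent that gives the Stokes multiplier in \cite{HKNO}, and the field behind two knife edges in \cite{MHI}, also enters the wave trace.

Next, let $\gamma$ be primitive, with just two vertices, geometric and of opposite signs. If they are a distance $\ell$ apart, then $W_\gamma=\mathbb E\beta(\ell)_+$, and \eqref{mass} equals $\sqrt{\ell(L-\ell)}/4\pi$. This is the configuration treated in \cite{FHH}.

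Now let $\gamma$ have three vertices, with signs $+,+,-$, and let $\ell_3$ be the length of the segment joining the two like signs. The range of three numbers is half the sum of their mutual distances. Also, $\min(Y,Z)_+=Y_++Z_+-\max(Y,Z,0)$. These two identities evaluate \eqref{mass} as
\[
\frac1{8\pi}\Big(\sqrt{\ell_1(L-\ell_1)}+\sqrt{\ell_2(L-\ell_2)}-\sqrt{\ell_3(L-\ell_3)}\Big).
\]

\section{Application: The edge of a cylinder}\label{apptwo}

Let an edge of a cylinder have length $\ell$ and pass once through $P$, and let $\gamma$ be its $n$th iterate. Then $N_\gamma=n$ and $t_j=(j-1)\ell$. For partial sums $Y_j$ of exchangeable variables, Kac's identity \cite{Kac} reads $\mathbb E\max(0,Y_1,\dots,Y_n)=\sum_{j=1}^n\mathbb E(Y_j)_+/j$. Applied to $Y_j=-\beta(j\ell)$ it gives
\[
W_\gamma=-\sum_{j=1}^{n-1}\frac1j\sqrt{\frac{j(n-j)\ell}{2\pi n}}
=-\frac12\sqrt{\frac{n\ell}{2\pi}}\sum_{j=1}^{n-1}\frac1{\sqrt{j(n-j)}} .
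\]
Each orientation of $\gamma$ therefore contributes to $w$ the term
\[
-\frac{\ell}{8\pi}\sum_{j=1}^{n-1}\frac1{\sqrt{j(n-j)}}\;\delta(t-n\ell),
\]
together with a locally integrable function. This proves, for every $n$, the correction derived semiclassically in \cite{BPS}. Formula \eqref{mass} also covers edges carrying several cone points at arbitrary spacings.

\section{Application: The lengths that can be heard}\label{appthree}

Let $\mathcal L$ be the set of lengths of all closed geodesics, regular or diffractive. Let $\mathcal L_0$ be the set of lengths of those with no strict vertex.

\begin{corollary}
The wave trace is real analytic on $(0,\infty)\setminus\mathcal L$. A number $L>0$ belongs to $\mathcal L_0$ if and only if $w$ is not an integrable function near $L$. In particular, the spectrum of $X$ determines $\mathcal L_0$. Moreover, if $L$ is the length of exactly one closed geodesic, up to reversal, then $w$ is not smooth at $L$.
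\end{corollary}

\begin{proof}
Each term of \eqref{trace} is analytic away from its own length, and the terms with $k\ge1$ are locally integrable. Let $L\in\mathcal L_0$. If $A(L)>0$, then $w$ has a singularity of type $\tau_+^{-3/2}$, which no other term can cancel. If $A(L)=0$, then no geodesic of length $L$ has $b_+=1$ or $b_-=1$, because it would bound a cylinder. All the masses \eqref{mass} at $L$ are then positive, and there is at least one. The last assertion now follows from \eqref{strict}, since $f(0)$ is non-zero and is unchanged by reversal.
\end{proof}

\section{Rigorous proofs of the trace formula and its singularities}\label{proofs}

\subsection{Notation}\label{notation}
Let $\kappa\ge1$, $d(x)=\operatorname{dist}(x,Q)$ and $\lgp r=1+\log_+(1/r)$. For large $R$, let $\chi$ be a smooth function equal to $1$ on $(-\infty,R]$ and to $0$ on $[R+1,\infty)$, with derivatives bounded independently of $R$. Since $\|S(\theta)\|\le1$, $\|E_r\|_\infty=\e^{-\kappa r}$ and $\|E_r\|_2^2=2K_0(2\kappa r)$, we have
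\begin{equation}\label{Gbound}
|G_c|\le C\e^{-\kappa\ell_c}\sqrt{\lgp r_0\,\lgp r_n},
\end{equation}
with $C$ absolute. Integration by parts gives, for $r\le R+1$ and every $N$,
\begin{equation}\label{gbound}
|g_r(\nu)|\le C_{N,R}\,\kappa^N\e^{-\kappa r}\lgp r\,(1+|\nu|)^{-N}.
\end{equation}
The transforms of $\e^{\pm u}E_r$ obey the same bound when $r$ is bounded below.

A pair $(x,y)$ of points outside $Q$ is \emph{generic} if no path from $x$ to $y$ of length at most $R+2$ has a geometric first or last vertex. Near a generic pair, the paths with $\chi(\ell_c)\ne0$ vary smoothly, and none is created or destroyed.

Put $\ee(\psi)=(\cos\psi,\sin\psi)$ for complex $\psi$, and extend the scalar product bilinearly. In oriented Euclidean charts at $x$ and $y$, let $\varphi_0$ and $\varphi_n$ be the directions of the first and last segments of $c$, and put $\psi_j=\varphi_j+\im u_j$. Then
\[
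E_{r_0}(u_0)=\e^{-\kappa\langle p_1-x,\ee(\psi_0)\rangle},\qquad
E_{r_n}(u_n)=\e^{-\kappa\langle y-p_n,\ee(\psi_n)\rangle}.
\]
The remaining factors in \eqref{chain} depend on $(x,u_0)$ and $(y,u_n)$ only through $\psi_0$ and $\psi_n$. At a generic pair they are holomorphic near the two contours, so by Cauchy's theorem these contours may be held fixed while $x$ and $y$ move slightly. Consequently,
\begin{equation}\label{insert}
\nabla_x\text{ inserts the factor }\kappa\,\ee(\psi_0),\qquad \nabla_y\text{ inserts the factor }-\kappa\,\ee(\psi_n).
\end{equation}
The same holds when $n=0$. It also holds after multiplying the integrand by a function of $(\psi_0,\psi_n)$ that is holomorphic near the contours and grows at most exponentially. In particular, $(\Delta_y+\kappa^2)G_c=0$ near a generic pair.

\subsection{The cancellation at multiple shadow boundaries}
Paths of bounded length have convergent subsequences. The following lemma shows that, although paths appear and disappear in the limit, the sum of their chains is continuous.

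\begin{lemma}\label{cancel}
Let $c$ be a path of length at most $R+1$ from $x_0\notin Q$ to $y_0\notin Q$, with vertices $p_1,\dots,p_n$ and symbols $m_1,\dots,m_n$. Let $(x,y)\to(x_0,y_0)$ through generic pairs. Along a subsequence, the paths $c'$ from $x$ to $y$ that converge to $c$ form a fixed finite list, each obtained by omitting vertices from the two ends of $c$. Let $m_j^{c'}$ be the pointwise limit of the symbol of $c'$ at $p_j$, or $1$ if $p_j$ is omitted. Then
\begin{equation}\label{telescope}
\sum_{c'}\prod_{j=1}^nm_j^{c'}(\nu_j)=\prod_{j=1}^nm_j(\nu_j),
\end{equation}
and hence $\sum_{c'}M_{c'}\to M_c$ strongly.
\end{lemma}

\begin{proof}
By (F1), the segments of $c'$ that join two points of $P$ are eventually segments of $c$. So $c'$ is either a single segment, which we call \emph{direct}, or a path $c_{ij}$ that retains $p_i,\dots,p_j$. By \eqref{connect}, its limiting symbol at a retained vertex $p_h$ is $m_h-1$ if that vertex is lit and $m_h$ otherwise. Only $p_i$ and $p_j$ can be lit. The case $n=0$ is trivial. If $n=1$, the direct path exists exactly when $p_1$ is lit, which proves \eqref{telescope}.

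Let $n\ge2$. Let $\eps$ be the side of $x$ relative to the line of the first segment of $c$, and $\eps'$ the side of $y$ relative to the last. By genericity $\eps$ is well defined if $p_1$ is geometric; otherwise we choose it arbitrarily, and likewise for $\eps'$. We may assume that these signs, and those introduced below, are constant along the sequence.

Let $p_1,\dots,p_k$ be the maximal initial run of $\eps$-geometric vertices, and let $p_{l+1},\dots,p_n$ be the maximal final run of $\eps'$-geometric vertices. A segment from $x$ to $p_i$ passes all the earlier vertices on side $\eps$. Hence $c_{ij}$ exists exactly when $i\le k+1$, $j\ge l$ and $i\le j$. If $i<j$, then $p_i$ is lit exactly when $i\le k$, and $p_j$ is lit exactly when $j>l$.

If all vertices are geometric, develop $c$ into a line, and let $\varsigma_i$ be the side on which the chord from $x$ to $y$ passes $p_i$. The sequence $\varsigma_i$ takes values in $\{\eps,\eps'\}$ and can change only once, from $\eps$ to $\eps'$. The vertex of $c_{ii}$ is lit exactly when it is $\varsigma_i$-geometric. The direct path exists exactly when this holds for every $i$, which forces $k\ge l$. We now distinguish three cases, using
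\[
\sum_{i\le k}(m_i-1)m_{i+1}\cdots m_k=m_1\cdots m_k-1
\]
and its mirror image.

\emph{Case $k<l$.} There is no direct path, and every $c'$ retains $p_{k+1},\dots,p_l$, none of which is lit. The sums over $i$ and $j$ telescope separately and give \eqref{telescope}.

\emph{Case $k>l$.} The two runs overlap, so $\eps=\eps'$ and all vertices are $\eps$-geometric. The left side of \eqref{telescope} is
\[
1+\sum_i(m_i-1)+\sum_{i<j}(m_i-1)m_{i+1}\cdots m_{j-1}(m_j-1).
\]
This is the expansion of $\prod(1+(m_j-1))$ according to the first and last factors $m_j-1$ chosen.

\emph{Case $k=l$.} Now all vertices are geometric and $\eps=-\eps'$. Put $U=m_1\cdots m_k$ and $U'=m_{k+1}\cdots m_n$. Let $\eta$ be the indicator of $\varsigma_k=\eps$, with $\eta=1$ if $k=0$. Let $\eta'$ be the indicator of $\varsigma_{k+1}=\eps'$, with $\eta'=1$ if $k=n$. The paths with $i\le k<j$ give $(U-1)(U'-1)$. Those with $j=k$ give $U-\eta$, those with $i=k+1$ give $U'-\eta'$, and the direct path gives $\eta\eta'$. The total is $UU'+(1-\eta)(1-\eta')$, and the last product vanishes because $\varsigma_i$ cannot change from $\eps'$ to $\eps$.

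Finally, bounded pointwise convergence of symbols implies strong convergence of the operators, and $E_rE_{r'}=E_{r+r'}$. This gives the last assertion.
\end{proof}

\subsection{The Green function}

\begin{theorem}\label{green}
For all sufficiently large $\kappa$, the kernel of $(\Delta+\kappa^2)^{-1}$ at distinct points $x,y\notin Q$ is $G(x,y)=\sum_cG_c(x,y)$, the sum being over all paths from $x$ to $y$.
\end{theorem}

\begin{proof}
By (F1) and \eqref{Gbound} the series converges locally uniformly. For fixed $x$, its sum is $\bigO(\sqrt{\lgp d(y)})$ as $y\to Q$.

Take $x$ outside the countably many lines on which some path with at least two vertices has a geometric first vertex. For each $R$, the pair $(x,y)$ is then generic for $y$ outside finitely many line segments. Put $G^R=\sum_c\chi(\ell_c)G_c$. Lemma \ref{cancel}, \eqref{insert} and the identity $\nabla_y\ell_c=\ee(\varphi_n)$ show that $G^R$ and $\nabla_yG^R$ extend continuously across these segments. Thus, in the sense of distributions on $X\setminus Q$,
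\[
(\Delta_y+\kappa^2)G^R=\delta_x+\sum_c[\Delta_y,\chi(\ell_c)]G_c .
\]
On compact subsets of $X\setminus Q$, the last sum is $\bigO(\kappa\e^{(C-\kappa)R})$. Letting $R\to\infty$, we see that $\sum_cG_c-G$ solves the homogeneous equation on $X\setminus Q$.

This difference is $o(\log(1/d))$ near $Q$. Separation of variables on each cone then shows that it contains no singular mode, so it lies in the domain of $\Delta$ and must vanish. The identity extends to all $x,y$ by Lemma \ref{cancel} and the continuity of $G$.
\end{proof}

\subsection{A primitive for the diagonal of the Green function}\label{primitive}
A \emph{loop} at $x$ is a path from $x$ to $x$. Its turning angle at $x$ is $\omega=\varphi_0-\varphi_n\in(-\pi,\pi]$, and it is \emph{straight} if $\omega=0$. Call $x$ \emph{generic} if $(x,x)$ is generic and no loop at $x$ of length at most $R+2$ that has a vertex is straight.

The non-generic points lie in a finite union $\Gamma$ of algebraic arcs. By (F2), we need only check that no condition holds identically. Straightness confines $x$ to a line, and so does a geometric end vertex when $n\ge2$. When $n=1$, the angle $\theta_1$ is, up to a constant, the angle subtended at $x$ by two developed images of $p_1$. It is constant only if these coincide. The loop then retraces its first segment, so $\theta_1=0$, which is not geometric.

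Put $\zeta=\psi_0-\psi_n=\omega+\im(u_0-u_n)$ and
\begin{equation}\label{vector}
\begin{split}
\mathbf v=\frac{\ee\big(\frac{\psi_0+\psi_n+\pi}2\big)}{2\sin\frac\zeta2}
&=\tfrac12\Big(\ee(\psi_0)+\cot\tfrac\zeta2\;\ee(\psi_0+\tfrac\pi2)\Big)\\
&=\tfrac12\Big({-\ee(\psi_n)}+\cot\tfrac\zeta2\;\ee(\psi_n+\tfrac\pi2)\Big).
\end{split}
\end{equation}
This vector is $2\pi$-periodic in each variable and is covariant under rotations of the chart. It satisfies $\langle\mathbf v,\ee(\psi_0)-\ee(\psi_n)\rangle=1$. For a loop with $\omega\ne0$, define
\[
V_c(x)=\frac1{4\pi\kappa}\iint M_c(u_n,u_0)\,\mathbf v\id u_0\id u_n .
\]
By \eqref{insert}, at generic points
\begin{equation}\label{div}
\dv V_c(x)=G_c(x,x).
\end{equation}

The pole of $\mathbf v$ closes the chain of Cauchy kernels into a cycle. To isolate it, write $\cot\frac\zeta2=2/\zeta+\reg(\zeta)$. The function $\reg$ and its derivatives are bounded for $|\operatorname{Re}\zeta|\le\pi$, and $\reg(0)=0$. By \eqref{cauchy}, the term $2/\zeta$ contributes to $\kappa V_c$ a linear combination, with bounded coefficients, of integrals
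\begin{equation}\label{polar}
\int_{\R^{n+1}}c_\omega(\nu_0)\prod_{j=1}^nm_j(\nu_j)\;g_{r_0}(\nu_1-\nu_0)g_{r_1}(\nu_2-\nu_1)\cdots g_{r_n}(\nu_0-\nu_n)\id\nu ,
\end{equation}
in which either the first or the last $g_r$, as we choose, is replaced by the transform of $\e^{\pm u}E_r$. We call this the \emph{polar part} of $V_c$, and the rest its \emph{regular part}.

Fix $r_*>0$ so that the discs of radius $4r_*$ about the points of $Q$ are disjoint and conical. A loop at $x$ is \emph{short} if $d(x)<r_*$ and it stays in one of these discs. Otherwise it is \emph{long}.

\begin{lemma}\label{bounds}
Let $x$ be generic, and let $c$ be a long loop at $x$ with $\omega\ne0$ and $\ell_c\le R+1$. There are constants $\delta,C>0$, depending only on $X$ and $R$, with the following properties.
\begin{itemize}
\item[(i)] For some $j\in\{0,\dots,n\}$, the product of the symbols in \eqref{polar} is at most $C\one_{\eps\nu_0>0}\,\e^{-\delta(\eps\nu_j)_+}$ in modulus, where $\eps=\operatorname{sgn}\omega$.
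\item[(ii)] $|V_c(x)|\le C\kappa^C\e^{-\kappa\ell_c}/d(x)$.
\item[(iii)] For fixed $\kappa$, $d(x)V_c(x)\to0$ uniformly as $d(x)\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By symmetry, let $\omega>0$. If $\omega\ge\delta$, take $j=0$. If some vertex has $\min(a,a')\ge\delta$ in \eqref{symbol}, take that vertex. Otherwise $\theta_j\equiv\pm\pi+\delta_j$ with $0\le\delta_j<\delta$ for every $j$. The holonomy of the loop is then a rotation through $\omega+\sum\delta_j\in(0,(n+1)\delta)$. By (F2), this is impossible when $\delta$ is small enough.(ii), (iii) The length of an end segment of a long loop is bounded below, unless it is the radial segment from $x$ to a nearby point $q\in P$.

Suppose first that the length of the last segment is bounded below, and use the last form in \eqref{vector}. Part (i) and \eqref{gbound} bound the polar part by $C\kappa^C\e^{-\kappa\ell_c}\lgp d(x)$. The regular part is the trace of $S(\theta_n)\cdots S(\theta_1)$ composed with an operator whose kernel $T$ is $E_{r_0}(u_0)E_{r_n}(u_n)$ times a smooth factor. That factor and its derivatives are $\bigO(\e^{|u_n|})$. The inverse of $1+u^2-\partial_u^2$ is Hilbert--Schmidt, so the trace norm of $T$ is at most $C\|(1+u_n^2-\partial_{u_n}^2)T\|_{L^2(\R^2)}$. This gives the same bound. When $n=0$ we write $E_{r_0}=E_{r_0/2}E_{r_0/2}$ and argue in the same way. The case in which the length of the first segment is bounded below is symmetric.

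It remains to treat loops whose end segments are both radial, of length $r=d(x)$. Here $n\ge2$ and $\omega=\pi$. By the first form in \eqref{vector}, the components of $\mathbf v$ are combinations of
\[
\e^{\pm(u_0+u_n)/2}\operatorname{sech}\tfrac{u_0-u_n}2=\e^{\pm(u_0+u_n)/2}\int_\R\e^{\im\xi(u_0-u_n)}\operatorname{sech}(\pi\xi)\id\xi .
\]
Thus $\kappa V_c$ is an integral, against a finite measure, of pairings
\[
\big\langle h',S(\theta_n)E_{r_{n-1}}\cdots E_{r_1}S(\theta_1)h\big\rangle,\qquad |h|,|h'|\le\e^{|u|/2}E_r .
\]
Both $h$ and $h'$ have $L^2$ norm at most $C\e^{-\kappa r}r^{-1/2}$, which proves (ii). For each $B$, the norm of $h\one_{|u|\le B}$ stays bounded as $r\to0$. Also $\|E_{r_1}S(\theta_1)\one_{|u|>B}\|\to0$ as $B\to\infty$, uniformly in $\theta_1$, because $s_\alpha(\theta+\im v)=\bigO(\e^{-2\pi|v|/\alpha})$ for $|v|\ge1$. Hence $\|E_{r_1}S(\theta_1)h\|_2=o(r^{-1/2})$, which proves (iii).
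\end{proof}

We now put $V=\sum_c\chi(\ell_c)V_c$, summing over the loops at $x$ with $\omega\ne0$.

\begin{lemma}\label{jump}
Let $V^\pm$ be the one-sided limits of $V$ on an arc of $\Gamma$, and let $\mathbf n$ be the unit normal pointing towards the side of $V^+$. Then
\[
\int_\Gamma\langle V^--V^+,\mathbf n\rangle\id s=-\frac1{2\kappa}\sum_\gamma\frac{\chi(L_\gamma)}{N_\gamma}\,I_\gamma'(\kappa).
\]
\end{lemma}

\begin{proof}
Let $x\to x_0$, where $x_0\notin Q$ lies on just one arc of $\Gamma$. Group the loops at $x$ according to their limit $c$, which is a loop at $x_0$.

If $c$ is not straight, then $\mathbf v$ is smooth on the contours. By Lemma \ref{cancel}, the group tends to $\chi(\ell_c)V_c(x_0)$ from both sides, and so produces no jump. If $c$ is straight and has no vertex, then the nearby loop is straight too and does not occur in $V$.

Otherwise $c$ is a closed diffractive geodesic $\gamma$, based at a point $x_0$ of one of its segments. The arc of $\Gamma$ lies along this segment. Choose the chart so that the segment has direction $0$, and take $\mathbf n=\ee(-\pi/2)$. Let $x$ lie on side $\eps$. Then $\eps'=\eps$ in Lemma \ref{cancel}, and every nearby loop with a vertex has $\operatorname{sgn}\omega=\eps$. A direct loop is present exactly when $b_\eps=1$. It is straight, and so it is missing from $V$. By \eqref{telescope}, the limiting symbols of the group therefore add up to $\prod m_j-b_\eps$.

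By \eqref{vector}, the limit of $\langle\mathbf v,\mathbf n\rangle$ is
\[
-\frac{\cosh u_0}{\zeta}+\rho(u_0,u_n),\qquad
\rho=-\tfrac12\big(\im\sinh u_0+\reg(\im(u_0-u_n))\cosh u_0\big).
\]
The regular part tends to a multiple of the pairing of $\rho$ with $M_c-b_\eps E_L$. This does not depend on $\eps$, because $\rho(u,u)$ is odd and $E_L$ is even.

In the polar part $c_\omega\to\eps\one_{\eps\nu_0>0}$, and Lemma \ref{bounds}(i) justifies dominated convergence. Write $g_r^*$ for the transform of $\cosh u\,E_r$. Apart from the factor $\chi(L_\gamma)$, the group contributes to $\langle V^--V^+,\mathbf n\rangle$ the amount
\[
\frac1{2\kappa}\int\Big(\prod_{j=1}^nm_j(\nu_j)-b_+\one_{\nu_0>0}-b_-\one_{\nu_0<0}\Big)
g^*_{r_0}(\nu_1-\nu_0)g_{r_1}(\nu_2-\nu_1)\cdots g_{r_n}(\nu_0-\nu_n)\id\nu .
\]

We may replace $\nu_0$ by any $\nu_j$ in the indicators. Indeed, integrating $\one_{\nu_0>0}-\one_{\nu_j>0}$ over a common translation of all the variables gives $\nu_0-\nu_j$. This is odd under a simultaneous reflection, whereas all the kernels are even. The same argument shows that \eqref{Igamma} does not depend on which vertex is called $p_1$.

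After this replacement, integration over $\nu_0$ gives $g^*_{r_0}*g_{r_n}=g^*_\ell$, where $\ell=r_0+r_n$ is the length of the segment through $x_0$. The jump is thus constant along that segment. Integrating along it multiplies by $\ell$, and $\ell g_\ell^*=-\partial_\kappa g_\ell$. The sum over the $n$ segments of $\gamma$ is $-I_\gamma'(\kappa)/2\kappa$, and it counts each based loop $N_\gamma$ times.
\end{proof}

\subsection{The trace formula}

\begin{theorem}\label{tracethm}
For every surface $X$ as in \S\ref{background}, formula \eqref{trace} holds in the sense of distributions on $(0,\infty)$.
\end{theorem}

\begin{proof}
Let $Z(\kappa)$ be the integral over $X$ of the diagonal value of $G(x,y)-K_0(\kappa|x-y|)/2\pi$. By Theorem \ref{green}, (F1) and \eqref{Gbound}, for fixed $R$ and $\kappa\to\infty$,
\[
Z(\kappa)=\int_X\sum_c\chi(\ell_c)G_c(x,x)\id x+\bigO(\e^{-\kappa R}),
\]
where the sum runs over the loops at $x$. At generic points the straight loops are the regular closed geodesics. They contribute $\sum_L\chi(L)A(L)K_0(\kappa L)/2\pi$.

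By \eqref{div}, the other loops contribute the integral of
\[
\dv V-\sum_c\chi'(\ell_c)\langle\nabla\ell_c,V_c\rangle .
\]
Since $|\nabla\ell_c|\le2$, Lemma \ref{bounds}(ii) shows that the second term integrates to $\bigO(\kappa^C\e^{-\kappa R})$.

Apply the divergence theorem to the components of $\{d>r\}\setminus\Gamma$, on which $V$ and $\dv V$ are bounded, and let $r\to0$. The arcs of $\Gamma$ contribute the sum in Lemma \ref{jump}. The flux of the long loops through the circles $d=r$ tends to zero by Lemma \ref{bounds}(iii).

The short loops are those of an infinite cone. By scaling, their flux is $\kappa^{-2}$ times a function of $\kappa r$. It has a limit as $r\to0$, because their vector field is smooth and its divergence is integrable near the vertex. We conclude that
\begin{equation}\label{resolvent}
Z(\kappa)=\frac{c_X}{\kappa^2}+\sum_L\chi(L)\frac{A(L)}{2\pi}K_0(\kappa L)-\frac1{2\kappa}\sum_\gamma\frac{\chi(L_\gamma)}{N_\gamma}I_\gamma'(\kappa)+\bigO(\kappa^C\e^{-\kappa R})
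\end{equation}
for some constant $c_X$. Now $Z$ is the Laplace transform, at $\kappa^2$, of the heat trace with its area term removed. So $c_X$ is the constant term of the heat trace, whose value is the one stated in \S\ref{summary}; see \cite{Che}.

Fix a large $\kappa_1$. By Weyl's law, the series
\[
\sum_j\Big(\cos(t\sqrt{\lambda_j})\one_{t\ge0}-\frac{\delta'(t)}{\lambda_j+\kappa_1^2}\Big)
\]
converges to a tempered distribution. It is supported in $[0,\infty)$ and equals $w$ for $t>0$. Its Laplace transform is
\[
\kappa\Tr\big((\Delta+\kappa^2)^{-1}-(\Delta+\kappa_1^2)^{-1}\big)
=\kappa\Big(Z(\kappa)-Z(\kappa_1)-\frac{\Area(X)}{2\pi}\log\frac\kappa{\kappa_1}\Big).
\]
Insert \eqref{resolvent}. The functions $\kappa\log\kappa$, $1/\kappa$, $K_0(\kappa L)$ and $-I_\gamma'(\kappa)$ are Laplace transforms of tempered distributions supported in $[0,\infty)$. For $t>0$ these equal $t^{-2}$, $1$, $(t^2-L^2)_+^{-1/2}$ and $tJ_\gamma$, respectively. Thus the difference of the two sides of \eqref{trace}, with the sums weighted by $\chi$, extends to a tempered distribution supported in $[0,\infty)$ whose transform is $\bigO(\kappa^C\e^{-\kappa R})$.

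Write this distribution as a derivative, of some order, of a continuous function $F$ of polynomial growth supported in $[0,\infty)$. For $R'<R$, the integrals $\int_0^{R'}\e^{\kappa(R'-t)}F(t)\id t$ remain bounded as $\kappa\to\infty$. The theorem on bounded moments \cite{Mik} states that a continuous function with this property vanishes on $[0,R']$. Since $R$ is arbitrary, \eqref{trace} follows.
\end{proof}

\subsection{The coalescence of the poles with the saddle point}\label{singproof}
Let $B(\nu)$ be the bracket in \eqref{Igamma}. The integral of $|B|$ over a common translation of the $\nu_j$ grows at most linearly in their differences. Hence
\[
\langle\Phi_\gamma,h\rangle=\int_{\R^n}B(\nu)\,\widehat h(\nu_1-\nu_n,\nu_2-\nu_1,\dots,\nu_n-\nu_{n-1})\id\nu,\qquad
\widehat h(\xi)=\frac1{(2\pi)^n}\int h(u)\e^{\im\xi\cdot u}\id u,
\]
defines a tempered distribution on $\R^n$. With $\phi(u)=\sum\ell_j\cosh u_j$, we have $I_\gamma(\kappa)=\langle\Phi_\gamma,\e^{-\kappa\phi}\rangle$. We define $J_\gamma$ to be the push-forward of $\Phi_\gamma$ by $\phi$. It is tempered, is supported in $[L,\infty)$, and has Laplace transform $I_\gamma$.

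\begin{theorem}\label{singthm}
Let $\gamma$ be a closed diffractive geodesic with $k$ strict vertices and any number of geometric ones. Then $J_\gamma$ has the form \eqref{strict} if $k\ge1$, and the form \eqref{geometric} if $k=0$.
\end{theorem}

The proof relies on the following lemma, in which the singular factor $H$ is kept exact and only the smooth factors are approximated.

\begin{lemma}\label{homog}
Let $H$ be a homogeneous distribution on $\R^n$ of degree $2\mu-n$, where $2\mu$ is a non-negative integer. Let $a$ be real analytic on $\R^n$, and bounded together with each of its derivatives. Put $\Lambda=a(0)\langle H,\e^{-\sum\ell_ju_j^2/2}\rangle$, and let $J$ be the push-forward of $aH$ by $\phi$. Then, for some $f$ real analytic on $[0,\infty)$,
\[
J=\tau_+^{\mu-1}f(\sqrt\tau),\quad f(0)=\frac\Lambda{\Gamma(\mu)}\quad(\mu>0),\qquad\quad
J=\Lambda\delta(\tau)+\tau_+^{-1/2}f(\sqrt\tau)\quad(\mu=0).
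\]
\end{lemma}

\begin{proof}
Substitute $u=y/\sqrt\kappa$. As $\kappa\to\infty$, the function $a(u)\e^{-\kappa(\phi(u)-L)}$ tends to $a(0)\e^{-\sum\ell_jy_j^2/2}$ in the Schwartz space. By homogeneity, the Laplace transform of $J$ is therefore
\begin{equation}\label{watson}
\e^{-\kappa L}\kappa^{-\mu}\big(\Lambda+o(1)\big).
\end{equation}

In polar coordinates $u=\varrho\vartheta$, away from the origin, $H=\varrho^{2\mu-n}H_0(\vartheta)$ for a distribution $H_0$ on the sphere. The function $\phi(\varrho\vartheta)$ is strictly convex in $\varrho$, with a non-degenerate minimum at $0$. Hence the equation $\phi(\varrho\vartheta)=L+z^2$ has a solution $\varrho(z,\vartheta)$ equal to $z$ times a positive function that is real analytic for all real $z$ and all $\vartheta$. For $\tau=z^2>0$,
\[
J=\frac1{2z}\big\langle H_0,\,a(\varrho\vartheta)\varrho^{2\mu-1}\partial_z\varrho\big\rangle=\tau^{\mu-1}f_0(\sqrt\tau),
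\]
with $f_0$ real analytic on $\R$.

This determines $J$ up to a distribution supported at $\tau=0$, whose transform is $\e^{-\kappa L}$ times a polynomial in $\kappa$. If $\mu>0$, comparison of \eqref{watson} with Watson's lemma shows that the polynomial is zero and that $f_0(0)=\Lambda/\Gamma(\mu)$. If $\mu=0$, the finite part of $f_0(0)/\tau$ would add $-f_0(0)\e^{-\kappa L}\log\kappa$ to the transform. So $f_0(0)=0$, and the polynomial is the constant $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{singthm}]
Write $m_j=h_j+\widetilde m_j$, where $h_j=\one_{\eps_j\nu>0}$ at a geometric vertex and $h_j=0$ at a strict one. Each $\widetilde m_j$ decays exponentially, so its kernel is real analytic with bounded derivatives. Expanding the product gives $\Phi_\gamma=\sum_{\mathcal A}\Phi_{\mathcal A}$, where $\mathcal A$ is the set of geometric vertices at which $h_j$ is chosen. The subtraction in \eqref{Igamma} is assigned to the term with $|\mathcal A|=n$.

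If $|\mathcal A|<n$, the linear forms $u_{j+1}-u_j$, $j\in\mathcal A$, are independent. Then $\Phi_{\mathcal A}=aH$, where $H$ is the product of the kernels of $h_j$, $j\in\mathcal A$, and $a$ is the product of the other kernels. The factor $H$ is homogeneous of degree $-|\mathcal A|$. If $|\mathcal A|=n$, the corresponding bracket is homogeneous of degree $0$, and so $\Phi_{\mathcal A}$ is homogeneous of degree $-n$.

Lemma \ref{homog} therefore applies to every term, with $2\mu=n-|\mathcal A|\ge k$. This gives the forms \eqref{strict} and \eqref{geometric}. The leading coefficient comes from the term in which $\mathcal A$ contains all the geometric vertices.

We compute its constant $\Lambda$ on the Fourier side. Each $g_\ell$ is replaced by the heat kernel $(2\pi\ell)^{-1/2}\e^{-\nu^2/2\ell}$, each strict symbol by $D\delta(\nu)$, and each geometric symbol by $\one_{\eps_j\nu>0}$. If $k\ge1$, the integral factorises over the arcs. The $i$th arc gives $(2\pi L_i)^{-1/2}\mathsf P_i$, by the definition of the Brownian bridge. This proves \eqref{strict}. If $k=0$, put $y=\nu_1$ to obtain
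\[
\Lambda=\frac1{\sqrt{2\pi L}}\,\mathbb E\int_\R\Big(\prod_j\one_{\eps_j(y+\beta(t_j))>0}-b_+\one_{y>0}-b_-\one_{y<0}\Big)\id y .
\]
The integral over $y$, together with the symmetry $\beta\to-\beta$, gives \eqref{width}. The strict inequalities for $\mathsf P_i$ and $W_\gamma$ hold because a bridge has a positive joint density at distinct interior times.
\end{proof}

\section{Conclusion and discussion}\label{discussion}

We have expressed the wave trace of a flat surface with cone points as an exact sum over its closed geodesics, and found the singularity of every term. The infinite diffraction coefficient on a shadow boundary arises from evaluating a pole at a saddle point. When the poles are retained, as in \cite{HKNO}, each geometric diffraction becomes a one-sided constraint on a Brownian bridge.

Two limitations should be noted. First, \eqref{trace} is locally finite in $t$, and we do not claim that the series $\sum_\gamma I_\gamma(\kappa)$ converges for fixed $\kappa$. A geodesic whose holonomy is a very small rotation can have a very large term, and the constants in Lemma \ref{bounds} depend on $R$ for this reason. Second, the coefficients \eqref{coefficient} take both signs. We have therefore not excluded cancellation between distinct geodesics of equal length that have strict vertices. Formula \eqref{trace} reduces that question, at each length, to one about finitely many explicit integrals.

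\appendix

\section{Application to polygonal billiards}\label{polygons}

Let $\Omega$ be a bounded planar polygon, not necessarily convex. Let $X$ be its double, and let $\sigma$ be the reflection that exchanges the two copies. The Neumann and Dirichlet wave traces of $\Omega$ are
\[
\tfrac12(w+w_\sigma)\quad\text{and}\quad\tfrac12(w-w_\sigma),\qquad\text{where}\quad w_\sigma(t)=\Tr\big(\sigma\cos(t\sqrt\Delta)\big).
\]
It remains to find $w_\sigma$.

A \emph{$\sigma$-closed geodesic} of length $L>0$ is a doubly infinite path or straight line, parametrised by arc length up to translation, such that $\gamma(t+L)=\sigma\gamma(t)$. As before, $N_\gamma$ is the ratio of $L$ to the least period of $\gamma$; it may now be a half-integer. Let $p_1,\dots,p_n$ be the vertices in a half-open interval of length $L$. Put $I_\gamma=\frac12\e^{-\kappa L}$ if $n=0$, and otherwise
\begin{equation}\label{Isigma}
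I_\gamma(\kappa)=\int_{\R^n}\prod_{j=1}^nm_j(\nu_j)\;g_{\ell_1}(\nu_1+\nu_n)\prod_{j=2}^ng_{\ell_j}(\nu_j-\nu_{j-1})\id\nu .
\end{equation}
Again, $J_\gamma$ is the inverse Laplace transform of $I_\gamma$.

\begin{theorem}
For $t>0$,
\[
w_\sigma(t)=c_\sigma+\sum_\gamma\frac{t\,J_\gamma(t)}{2N_\gamma},
\]
where the sum runs over the $\sigma$-closed geodesics and the constant $c_\sigma$ depends only on the angles of $\Omega$. If $k\ge1$ of the vertices $p_1,\dots,p_n$ are strict, then \eqref{strict} holds. If $k=0$, then
\[
J_\gamma(t)=\tfrac12\,\mathbb P\Big(\eps_j\big(Y(t_j)-\tfrac12Y(L)\big)>0\text{ for all }j\Big)\,\delta(\tau)+\tau_+^{-1/2}f(\sqrt\tau),
\]
where $Y$ is a standard Brownian motion started at $0$.
\end{theorem}

\begin{proof}
We repeat the argument of \S\ref{primitive} and the proof of Theorem \ref{tracethm} for $Z_\sigma(\kappa)=\int_XG(x,\sigma x)\id x$. A loop is now a path from $x$ to $\sigma x$, and its final complex direction is pulled back to $x$ by $\sigma$. Since $\sigma$ reverses orientation, this replaces $u_n$ by $-u_n$. Theorem \ref{green} and Lemma \ref{cancel} are unchanged, and \eqref{div} still holds. There are five differences.

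(a) The holonomy of a direct loop is a glide reflection or a reflection. In the first case the loop is straight only on the axis, and in the second $\omega=\pi$. So there are no cylinder terms. We add these axes and $\partial\Omega$ to $\Gamma$. For loops with one vertex, $\theta_1$ is now a sum of two polar angles rather than a difference, so it is never locally constant.

(b) In \eqref{polar}, the last argument $\nu_0-\nu_n$ becomes $\nu_0+\nu_n$. The $n+1$ arguments of the kernels are then independent linear forms. Boundedness of the symbols therefore suffices for the estimates and for dominated convergence, and Lemma \ref{bounds}(i) is not needed. The proofs of parts (ii) and (iii) are otherwise unchanged, except for the loop treated in (d).

(c) At a straight limit loop, with $n\ge0$ vertices, every nearby loop has $\operatorname{sgn}\omega=\eps$, the direct one included. All of them occur in $V$, so by \eqref{telescope} their limiting symbols add up to $\prod m_j$ on both sides. The regular part is continuous. The polar part gives the jump in Lemma \ref{jump}, with no subtraction and with $I_\gamma$ given by \eqref{Isigma}. When $n=0$ we use $\int g_L(2\nu)\id\nu=\frac12\e^{-\kappa L}$. The distinct based loops of $\gamma$ fill an interval of length $L/N_\gamma$, which accounts for the factor $1/N_\gamma$.

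(d) At distance $y$ from a side of $\Omega$, there is a direct loop of length $2y$ that crosses the side at right angles. Its field points towards the side, and has modulus
\[
\frac1{8\pi\kappa}\int_\R\e^{-2\kappa y\cosh u}\operatorname{sech}u\id u\le\frac{\e^{-2\kappa y}}{8\kappa},
\]
with equality at $y=0$. It adds $|\partial\Omega|/4\kappa$ to $Z_\sigma$. After multiplication by $\kappa$, this is the transform of a distribution supported at $t=0$.

(e) The short loops at a corner all have $\omega=\pi$. The sum of their fields jumps only along the two sides, by the bounded amount found in (d), and its divergence is integrable. Its flux through a small circle therefore still has a limit, which by scaling is a constant multiple of $\kappa^{-2}$.

The passage from $Z_\sigma$ to $w_\sigma$ is the same as before, without the logarithmic term.

For the singularities, the case $n=0$ is immediate. If $n\ge1$, all $n$ linear forms at which the kernels of the $m_j$ are evaluated are now independent. Hence the proof of Theorem \ref{singthm} applies to every set $\mathcal A$. For $k\ge1$ the computation of $\Lambda$ is unchanged. For $k=0$, take $\nu_j=Y(t_j)-\frac12Y(L)$. Then $\nu_j-\nu_{j-1}$, for $j\ge2$, and $-\nu_1-\nu_n$ are independent increments of $Y$. The map from $\nu$ to these increments has determinant $\pm2$, which gives the factor $\frac12$.
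\end{proof}

\end{document}
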